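# Near-Optimal Private Query Release in Every Norm and Under Interaction

Claude

*Autonomous unpublished manuscript*

## Abstract

Nikolov, Talwar and Zhang gave efficient differentially private mechanisms whose mean squared error is within a polylogarithmic factor of optimal, for every query matrix $A\in\mathbb R^{d\times N}$ and every bound $n$ on the database size. They asked whether the same is possible for maximum error. We answer this question in two stronger forms.

First, the choice of norm does not matter. For every norm given by an oracle and every small enough constant $\varepsilon$, we give a polynomial-time $(\varepsilon,\delta)$-differentially private mechanism whose error is within $\mathrm{polylog}(Nn/\delta)$ of the optimum for $A$ and $n$.

Second, for maximum error the queries need not be known in advance. We give a polynomial-time mechanism with pure differential privacy that answers adaptively chosen queries. Its error is within four logarithmic factors of that of the best mechanism that sees all the queries beforehand, has unlimited time, and satisfies only approximate privacy.

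Neither mechanism computes the optimal error. Under the Exponential Time Hypothesis, no polynomial-time algorithm approximates it within a polylogarithmic factor.

## 1 Introduction

A database of at most $n$ people, each of one of $N$ types, is described by a histogram $x\in\mathbb R^N$ with $\|x\|_1\le n$. A workload of $d$ linear queries is a matrix $A\in\mathbb R^{d\times N}$. A differentially private mechanism [DMNS06] approximates $Ax$ while hiding the contribution of each person. The error this requires depends strongly on $A$, so one would like an algorithm that does nearly as well as possible on every workload.

Hardt and Talwar [HT10] began this program for databases of unbounded size, the *dense* case. Nikolov, Talwar and Zhang [NTZ13] extended it to the *sparse* case, where the bound $n$ can reduce the optimal error by polynomial factors. Their mechanism adds correlated noise and then solves a least squares problem. The second step is tied to the Euclidean norm, and they left the sparse case open for $\ell_\infty$ error. Matrix-valued statistics and transportation distances call for yet other norms.

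**Question 1.** Given $A$, $n$ and a norm, can an efficient mechanism nearly achieve the optimal error?

In practice, analysts choose queries after seeing earlier answers. Private multiplicative weights [HR10] allows this. However, its guarantee of $\tilde O(\sqrt n)$ error does not improve on easy workloads, where the optimum may be polylogarithmic.

**Question 2.** Can an efficient interactive mechanism nearly achieve the error that would have been optimal, for the given $n$, had the queries been announced in advance?

The mechanisms of [NTZ13] come with an efficiently computable lower bound that matches their error.

**Question 3.** Is there such a bound for $\ell_\infty$ error in the sparse case?

### 1.1 Results

Throughout, $0<\varepsilon\le 1/8$, $0\le\delta\le\varepsilon$ and $\varepsilon n\ge1$. For a norm $\|\cdot\|_X$ on $\mathbb R^d$, let $\mathrm{opt}^X_{\varepsilon,\delta}(A,n)$ be the least worst-case expected error of an $(\varepsilon,\delta)$-differentially private ($(\varepsilon,\delta)$-DP) mechanism on databases of size at most $n$. We write $\mathrm{opt}^\infty$ for the $\ell_\infty$ norm. As in [NTZ13], *efficient* means polynomial in $d$, $N$, $n$ and the input length.

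**Theorem 1.** *Given $A$, $n$, $\varepsilon$, $\delta>0$ and an oracle for a norm $\|\cdot\|_X$, there is an efficient $(\varepsilon,\delta)$-DP mechanism $\mathcal M$ such that, whenever $\|x\|_1\le n$,*
$$\mathbb E\|\mathcal M(x)-Ax\|_X\le \varepsilon^{-1}\,\mathrm{polylog}(Nn/\delta)\cdot \mathrm{opt}^X_{\varepsilon,\delta}(A,n).$$

The ratio depends on neither the norm nor $d$. This answers Question 1 whenever $1/\varepsilon$ is at most polylogarithmic. The exponent of the logarithm is large, and we have not optimized it. For $\ell_\infty$ error our second mechanism has a much better ratio, for all $\varepsilon$, and it also answers Question 2.

**Theorem 2.** *Given $N,n,d,\varepsilon$ and $\beta\in(0,1)$, there is an efficient interactive $(\varepsilon,0)$-DP mechanism that answers $d$ adaptively chosen queries $q_1,\dots,q_d\in[-1,1]^N$ with the following guarantee. Let $A_t$ be the matrix with rows $q_1,\dots,q_t$. If $\|x\|_1\le n$, then with probability at least $1-\beta$, for every $t$ the error on $q_t$ is at most*
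$$O\big(\log^2 n\,\log(Nn)\,\log(dn/\beta)\big)\cdot\big(\mathrm{opt}^\infty_{\varepsilon,\delta}(A_t,n)+1/\varepsilon\big).$$
*This holds for every $\delta\le\varepsilon$. The term $1/\varepsilon$ can be dropped if $A_t$ has an entry $\pm1$, as every nonzero workload of counting queries does.*

Thus efficiency, adaptivity and pure privacy together cost only a polylogarithmic factor, on each workload and at each database size. For example, suppose the queries happen to be halfspaces in a fixed dimension $p\ge2$. The bound we prove (Theorem 6), combined with [LSV86, Mat95], gives error $\tilde O((\varepsilon n)^{1/2-1/(2p)}/\varepsilon)$, although the mechanism is told nothing about the geometry.

The answer to Question 3 is negative.

**Theorem 3.** *Assume the Exponential Time Hypothesis (ETH), and fix $\varepsilon=1/8$ and $\delta\le\varepsilon$. For some constant $c$, no deterministic polynomial-time algorithm approximates $\mathrm{opt}^\infty_{\varepsilon,\delta}(A,n)$ within a factor $N^{1/(\log\log N)^c}$, even for $A\in\{-1,0,1\}^{N\times N}$ and $n\le 8N$.*

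### 1.2 Techniques

For Theorem 1 we maintain a public estimate $\hat x$ such that $x-\hat x$ is the sum of a vector causing small error and a vector of $\ell_1$ norm at most $M$. Each round halves $M$.

The decomposition of $x-\hat x$ is not unique, and an arbitrary choice could be very sensitive to $x$. We choose by maximum entropy, which is stable in Hellinger distance regardless of the norm. This stability alone does not make a sample private, because the distribution may memorize individuals. So we draw several hidden samples, fit a maximum entropy distribution to each, and release a sample from a softened pointwise minimum of the fits.

This step is accurate as long as samples are representative. If they are not, Elton's theorem produces columns of $A$ that behave like the basis of $\ell_1$, and a reconstruction attack on those columns defeats every private mechanism. Elton's theorem thus plays the role that restricted invertibility plays in [NTZ13].

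For Theorem 2 we build an online analogue of the base decomposition of [NTZ13]. It consists of a chain of subspaces and a weight on each type. A query splits into one piece per subspace and a remainder. We predict the pieces with perceptrons and the remainder with multiplicative weights, and we check each prediction by a private threshold test.

Only wrong predictions consume privacy. When one occurs, we raise the weights of the types it involves, which steers later pieces away from them. If the subspaces grow too fast, the queries contain a large subdeterminant, which justifies a larger error.

### 1.3 Related Work

**Offline mechanisms.** Near-optimal mechanisms for the dense case appear in [HT10, BDKT12, NTZ13, ENU20]. Dadush et al. [DNTT18] approximate hereditary discrepancy, the quantity behind the dense case, in arbitrary norms. The sparse-case mechanisms of [NTZ13, Nik15] concern mean squared error. Błasiok et al. [BBNS19] give instance-dependent sample complexity bounds whose gap grows as the target error shrinks.

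Our lower bounds are variants of known ones. The first is the reconstruction attack of Dinur and Nissim [DN03], close to Roth's fat-shattering bound [Rot10]. The second follows, up to a logarithm, from [MN12, LSV86].

**Interactive mechanisms.** Nikolov, Tang and Ullman [NTU26] match the dense-case optimum for oblivious online queries, and Nikolov and Tang [NT26] do so for adaptive queries. Both results lose polylogarithmic factors and use approximate privacy. For the sparse case, [NTU26] use the median mechanism to obtain error $\tilde O((nh)^{1/3})$ at constant $\varepsilon$, where $h$ is the discrepancy lower bound. They note that no mechanism approaching $h$ in $\ell_\infty$ was known, even offline.

**Borrowed ideas.** Section 3 uses the duality for relaxed maximum entropy problems [DPS07]. It also uses sample-and-aggregate with smoothed order statistics [NRS07].

Section 4 follows the predict-and-test paradigm of [HR10, GRU12]. The use of several layers of Euclidean learners appears in [NT26], and our learner for the remainder is the Prod algorithm of [CMS07]. Charging individuals only for positive tests originates in [KMS21, CL23], under approximate privacy.

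Fitzsimons [Fit26] obtained the worst-case $\sqrt n$ rate offline under pure privacy, and Zou [Zou26] did so efficiently by sparsely perturbing the input. The hidden list in Section 4.1 is a multiplicative relative of Zou's perturbation. What is new there is that negative tests are free.

**Roadmap.** Section 2 contains preliminaries and the lower bounds. Sections 3, 4 and 5 prove Theorems 1, 2 and 3. Section 6 lists what remains open.

## 2 Preliminaries

Let $m=\lfloor\varepsilon n\rfloor$, let $B_1^N$ be the $\ell_1$ unit ball, and let $U=\{\pm e_1,\dots,\pm e_N\}$. For $y\in\mathbb R^U$ put $\bar y=\sum_{u\in U}y_uu\in\mathbb R^N$. For positive weights $w\in\mathbb R^N$ put $\|v\|_w^2=\sum_iw_iv_i^2$. The matrix $A|_S$ consists of the columns of $A$ indexed by $S$.

### 2.1 Geometry

We use two measures of the difficulty of a workload:
$$\mathrm{recLB}(A,m)=\max_{1\le|S|\le m}|S|\min_{\|z\|_1=1}\|A|_Sz\|_X,\qquad \mathrm{detLB}(A,m)=\max_{k\le m}\max_G|\det G|^{1/k}.$$
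Here $G$ ranges over the $k\times k$ submatrices of $A$.

We need Mendelson and Vershynin's form of Elton's theorem. They state it for Gaussian coefficients, which implies the version for random signs. Seminorms are handled by passing to a quotient.

**Theorem 4 ([MV03]).** *There is an absolute constant $c_0\in(0,1]$ with the following property. Let $|\cdot|$ be a seminorm, let $|u_1|,\dots,|u_t|\le1$, and suppose $\mathbb E|\sum_i\sigma_iu_i|\ge\tau t>0$ for independent uniform signs $\sigma_i$. Then there is $I\subseteq[t]$ of size at least $c_0\tau^2t$ such that $|\sum_{i\in I}a_iu_i|\ge c_0\tau\sum_{i\in I}|a_i|$ for all real $a_i$.*

**Lemma 1.** *Let $q_1,\dots,q_k$ be rows of $A$, with $k\le m$. Suppose each $q_s$ has $\|\cdot\|_w$-distance more than $r/\sqrt k$ from the span of $q_1,\dots,q_{s-1}$. Then $r^2<e\|w\|_1\,\mathrm{detLB}(A,m)^2$.*

*Proof.* Let $Q$ have these rows, and let $\Delta=\mathrm{detLB}(A,m)$. The Gram determinant is the product of the squared distances. By the Cauchy–Binet formula,
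$$(r^2/k)^k<\det(Q\,\mathrm{diag}(w)Q^T)=\sum_{|S|=k}\det(Q|_S)^2\prod_{i\in S}w_i\le\frac{\Delta^{2k}\|w\|_1^k}{k!}.$$
Now use $k!\ge(k/e)^k$. ∎

### 2.2 Poisson Sampling

For a positive vector $y$, let $\mathrm{Poi}(y)$ be the random vector with independent Poisson coordinates of means $y_u$. We view it as a multiset. The Hellinger distance is $\mathcal H(y,y')=\|\sqrt y-\sqrt{y'}\|_2$. Probability vectors satisfy $\|y-y'\|_1\le2\mathcal H(y,y')$.

**Lemma 2.** *Let $\gamma\le1$. Suppose that $\mathcal H(y,y')\le\gamma$ and that $|\ln(y_u/y'_u)|\le\gamma$ for all $u$. Then for every event $E$ and every $\kappa>0$,*
$$\Pr[\mathrm{Poi}(y)\in E]\le e^{\gamma\kappa}\Pr[\mathrm{Poi}(y')\in E]+e^{14-\kappa}.$$

*Proof.* Let $\rho_u=\ln(y_u/y'_u)$ and $S\sim\mathrm{Poi}(y)$. The log-likelihood ratio at $S$ is $Z=\sum_u\big(S_u\rho_u-y_u(1-e^{-\rho_u})\big)$. For $|s|\le1$ we have $e^s\le1+s+s^2$ and $s^2\le7(1-e^{-s/2})^2$. Hence
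$$\ln\mathbb Ee^{Z/\gamma}=\sum_uy_u\Big(e^{\rho_u/\gamma}-1-\frac{1-e^{-\rho_u}}\gamma\Big)\le\frac2{\gamma^2}\sum_uy_u\rho_u^2\le\frac{14}{\gamma^2}\mathcal H(y,y')^2\le14.$$
By Markov's inequality, $\Pr[Z>\gamma\kappa]\le e^{14-\kappa}$, which gives the claim. ∎

### 2.3 Differential Privacy

A mechanism is $(\varepsilon,\delta)$-DP if $\Pr[\mathcal M(x)\in E]\le e^\varepsilon\Pr[\mathcal M(x')\in E]+\delta$ for all events $E$ whenever $\|x-x'\|_1\le1$. An interactive mechanism is private if its transcript with every analyst is private. Privacy parameters add under adaptive composition and are preserved by post-processing.

#### 2.3.1 Optimality for Linear Queries

We define
$$\mathrm{opt}^X_{\varepsilon,\delta}(A,n)=\inf_{\mathcal M}\ \max_{x\in\mathbb N^N,\ \|x\|_1\le n}\mathbb E\|\mathcal M(x)-Ax\|_X,$$
where $\mathcal M$ ranges over $(\varepsilon,\delta)$-DP mechanisms. These competitors need only handle nonnegative integer histograms. Our mechanisms are private on all of $\mathbb R^N$ and accurate on all of $nB_1^N$.

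#### 2.3.2 Noise Lower Bounds

**Lemma 3.** *We have* (a) $\mathrm{opt}^X_{\varepsilon,\delta}(A,n)=\Omega(\mathrm{recLB}(A,m)/\varepsilon)$ *and* (b) $\mathrm{opt}^\infty_{\varepsilon,\delta}(A,n)=\Omega(\mathrm{detLB}(A,m)/\varepsilon)$.

*Proof.* Let $s=\lfloor1/(8\varepsilon)\rfloor\ge1/(16\varepsilon)$. Suppose an $(\varepsilon,\delta)$-DP mechanism $\mathcal M$ has error at most $sR$, where $R>0$. For a set $S$ of $k\le m$ columns, let $Z$ be uniform on $\{0,1\}^S$ and let $Y=\mathcal M(sZ)/s$. Since $sk\le n$, we have $\mathbb E\|Y-A|_SZ\|_X\le R$.

Neighboring inputs give output laws at total variation distance at most $\varepsilon+\delta$. So flipping one bit of $Z$ moves the law of $Y$ by at most $2\varepsilon s\le1/4$. Consequently, any guess of $Z_i$ from $Y$ and the other bits is wrong with probability at least $3/8$.

(a) Let $S$ attain $\mathrm{recLB}(A,m)$, and let $\hat Z\in\{0,1\}^S$ minimize $\|Y-A|_S\hat Z\|_X$. Then
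$$2R\ge\mathbb E\|A|_S(\hat Z-Z)\|_X\ge\frac{\mathrm{recLB}(A,m)}k\,\mathbb E\|\hat Z-Z\|_1\ge\frac38\,\mathrm{recLB}(A,m).$$

(b) Let $G$ attain $\Delta=\mathrm{detLB}(A,m)>0$. Let $S$ be its column set, and restrict $Y$ to its rows. A bit that cannot be guessed with error below $3/8$ has conditional entropy at least $3/4$ bits. By the chain rule, $H(Z\mid Y)\ge3k/4$.

Let $F_y=\{z\in\{0,1\}^S:\|Gz-y\|_\infty\le32R\}$. Then $Z\notin F_Y$ with probability at most $1/32$, and the binary entropy of $1/32$ is below $0.21$. Hence
$$H(Z\mid Y)\le0.21+k/32+\log_2\max_y|F_y|,$$
so some $F_y$ has more than $2^{k/2}$ elements. Since $\sum_{i\le k/10}\binom ki\le2^{0.47k}$, the Sauer–Shelah lemma shows that $F_y$ shatters a set $I$ of more than $k/10$ coordinates.

The projection of $32R\cdot G^{-1}[-1,1]^k$ onto the coordinates $I$ therefore contains a unit cube. By the volume formula for zonotopes and Jacobi's identity for minors of the inverse,
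$$1\le(64R)^{|I|}\sum_{|I'|=|I|}\big|\det(G^{-1})_{I,I'}\big|\le(64R)^{|I|}\,2^k\,\frac{\Delta^{k-|I|}}{\Delta^k}.$$
Thus $R\ge2^{-16}\Delta$. ∎

## 3 Algorithms for Approximate Privacy

In this section we prove Theorem 1. Scale $A$ so that its longest column has $X$-norm one, and write $\|z\|=\|Az\|_X$. Then $\|z\|\le\|z\|_1$ and $\mathrm{recLB}(A,m)\ge1$. Fix the parameters
$$J=\lceil\log_2n\rceil,\quad L=\lceil9J\ln(2N)\rceil,\quad\kappa=\Big\lceil14+\ln\frac{3J^3}\delta\Big\rceil,\quad g=3L\kappa+1,\quad\gamma=\frac\varepsilon{4J^3\kappa}.$$

### 3.1 The Maximum Entropy Map

For $\lambda>0$ let $K_\lambda=\{\theta\in[-1,1]^N:\langle\theta,z\rangle\le\lambda\|z\|\text{ for all }z\}$. By convex duality, its support function is the seminorm
$$|z|_\lambda=\max_{\theta\in K_\lambda}\langle\theta,z\rangle=\min_{c\in\mathbb R^N}\big(\lambda\|c\|+\|z-c\|_1\big).\tag{1}$$

Let $\psi(\theta)=\ln\sum_{u\in U}e^{\langle\theta,u\rangle}$, which is strictly convex. For $v\in\mathbb R^N$ define
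$$\theta_v=\arg\max_{\theta\in L\cdot K_\lambda}\big(\langle\theta,v\rangle-\psi(\theta)\big),\qquad\pi_v(u)=e^{\langle\theta_v,u\rangle-\psi(\theta_v)}.$$
Then $\pi_v$ is a distribution on $U$ with mean $\bar\pi_v=\nabla\psi(\theta_v)$.

**Lemma 4.** *For all $v,v'\in\mathbb R^N$:*

1. $\pi_v(u)\ge e^{-3L}$ *for all $u\in U$;*
2. $|v-\bar\pi_v|_\lambda\le\min_{b\in B_1^N}|v-b|_\lambda+1/(9J)$;
3. $\mathcal H(\pi_v,\pi_{v'})^2\le\frac L2|v-v'|_\lambda$.

*Proof.* Claim 1 follows from $\|\theta_v\|_\infty\le L$ and $2N\le e^L$. For the other claims we use the optimality condition
$$\langle v-\bar\pi_v,\theta-\theta_v\rangle\le0\quad\text{for all }\theta\in L\cdot K_\lambda.\tag{2}$$

Since $\pi_v$ has entropy at most $\ln(2N)$, we have $\langle\theta_v,\bar\pi_v\rangle\ge\psi(\theta_v)-\ln(2N)\ge\|\theta_v\|_\infty-\ln(2N)$. So for $b\in B_1^N$, condition (2) gives
$$L|v-\bar\pi_v|_\lambda=\langle\theta_v,v-b\rangle+\langle\theta_v,b-\bar\pi_v\rangle\le L|v-b|_\lambda+\ln(2N).$$
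This proves claim 2.

Next, add (2) for $v$ at $\theta_{v'}$ to (2) for $v'$ at $\theta_v$. We obtain
$$\sum_u\big(\pi_v(u)-\pi_{v'}(u)\big)\ln\frac{\pi_v(u)}{\pi_{v'}(u)}=\langle\bar\pi_v-\bar\pi_{v'},\theta_v-\theta_{v'}\rangle\le\langle v-v',\theta_v-\theta_{v'}\rangle\le2L|v-v'|_\lambda.$$
Claim 3 follows from the inequality $(a-b)\ln(a/b)\ge4(\sqrt a-\sqrt b)^2$. ∎

The next lemma relates sampling error to the lower bound.

**Lemma 5.** *Let $\pi$ be a distribution on $U$, let $0<k\le m$, and let $S\sim\mathrm{Poi}(k\pi)$. For an absolute constant $C$,*
$$\mathbb E\,|\bar S/k-\bar\pi|_\lambda\le C\big(\lambda\,\mathrm{recLB}(A,m)/k\big)^{1/3}.$$

*Proof.* Let $S'$ be an independent copy of $S$. By Jensen's inequality, $\mathbb E|\bar S-k\bar\pi|_\lambda\le\mathbb E|\bar S-\bar S'|_\lambda$. The difference $\bar S-\bar S'$ is distributed as $\sum_{i\le t}\sigma_iu_i$, where $t$ is Poisson with mean $2k$, the $u_i$ are drawn from $\pi$, and the $\sigma_i$ are uniform signs, all independently.

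Fix $t$ and the $u_i$, and suppose $\mathbb E_\sigma|\sum_i\sigma_iu_i|_\lambda=\tau t>0$. Note that $\tau\le1$. Theorem 4 gives at least $c_0\tau^2t$ of the $u_i$, necessarily on distinct coordinates, on whose span
$$\lambda\|z\|\ge|z|_\lambda\ge c_0\tau\|z\|_1.$$
Keeping at most $m$ of these coordinates gives $\lambda\,\mathrm{recLB}(A,m)\ge c_0^2\tau^3\min(t,k)$. Therefore
$$\tau t\le\big(\lambda\,\mathrm{recLB}(A,m)/c_0^2\big)^{1/3}\big(t^{2/3}+tk^{-1/3}\big).$$
The last factor has expectation at most $4k^{2/3}$. ∎

### 3.2 Private Resampling

> **Algorithm 1: Resample**
>
> *Public input:* $0<M\le n$ and $\lambda>0$. *Private input:* $z\in\mathbb R^N$.
>
> 1. Let $v=z/M$, $k=\gamma^2M/(gL)$ and $k'=k/(L\kappa^2)$.
> 2. Draw independent batches $S_1,\dots,S_g\sim\mathrm{Poi}(k\pi_v)$.
> 3. For each batch, let $\pi^b=\pi_{\bar S_b/k}$.
> 4. For each $u\in U$, sort $\pi^1(u),\dots,\pi^g(u)$ as $\pi^{(0)}(u)\le\dots\le\pi^{(g-1)}(u)$, and let $f(u)=\max_{0\le i<g}e^{-i/\kappa}\pi^{(i)}(u)$.
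> 5. Draw $S\sim\mathrm{Poi}(k'f)$ and output $\hat z=M\bar S/k'$.

**Lemma 6.** *Algorithm 1 is $(\varepsilon/(2J^3),\ \delta/J^3)$-DP as a function of $z$.*

*Proof.* Let $\delta'=e^{14-\kappa}\le\delta/(3J^3)$. We first show that steps 3–5 are $(1,\delta')$-DP as a function of the batches.

Add or remove one element in batch $b$, and denote the new quantities by $\tilde\pi$ and $\tilde f$. Only $\pi^b$ changes, so $\pi^{(i)}\le\tilde\pi^{(i+1)}$ for $i<g-1$. The term $i=g-1$ in $f(u)$ is at most $e^{-3L}\le\tilde f(u)$. Thus $f\le e^{1/\kappa}\tilde f$, and symmetrically $\tilde f\le e^{1/\kappa}f$.

Order statistics and maxima are 1-Lipschitz in the sup norm, so $|\sqrt f-\sqrt{\tilde f}|\le|\sqrt{\pi^b}-\sqrt{\tilde\pi^b}|$ pointwise. By Lemma 4,
$$\mathcal H(k'f,k'\tilde f)^2\le k'L/k=1/\kappa^2.$$
Lemma 2, with $1/\kappa$ in place of $\gamma$, now gives $(1,\delta')$-DP.

Next fix an output event, and let $F(\mathbf S)$ be its probability given the batches $\mathbf S\in\mathbb N^{[g]\times U}$. For intensities $y$ on $[g]\times U$, let $P(y)=\mathbb EF(\mathbf S)$ with $\mathbf S\sim\mathrm{Poi}(y)$. Differentiating the Poisson law and using the privacy just proved,
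$$|\partial P/\partial y_i|=\big|\mathbb E[F(\mathbf S+e_i)-F(\mathbf S)]\big|\le2(P(y)+\delta').$$
So $\ln(P+\delta')$ is 2-Lipschitz in the $\ell_1$ norm.

Let $y$ and $y'$ be the intensities used in step 2 on two neighboring inputs. By Lemma 4, $\mathcal H(y,y')^2\le gkL/M=\gamma^2$. Put $\rho_i=\ln(y_i/y'_i)$. Let $y''$ agree with $y'$ where $|\rho_i|>\gamma$, and with $y$ elsewhere. If $|\rho_i|>\gamma$, then
$$|y_i-y_i'|=\coth(|\rho_i|/4)\Big(\sqrt{y_i}-\sqrt{y'_i}\Big)^2\le\frac5\gamma\Big(\sqrt{y_i}-\sqrt{y'_i}\Big)^2.$$
Hence $\|y-y''\|_1\le5\gamma$. The pair $y'',y'$ satisfies the hypotheses of Lemma 2. Therefore
$$P(y)\le e^{10\gamma}\big(P(y'')+\delta'\big)\le e^{10\gamma}\big(e^{\gamma\kappa}P(y')+2\delta'\big)\le e^{2\gamma\kappa}P(y')+3\delta'.$$
Finally, $2\gamma\kappa=\varepsilon/(2J^3)$. ∎

**Lemma 7.** *There is a number $R^*=\mathrm{polylog}(Nn/\delta)\cdot\mathrm{recLB}(A,m)/\varepsilon^2$, independent of $M$, with the following property. If $R\ge R^*$ and $\lambda=M/(2JR)$, then with probability at least $1-1/(2J)$,*
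$$|z-\hat z|_\lambda\le\min_{\|b\|_1\le M}|z-b|_\lambda+M/(2J).$$

*Proof.* Let $a=1/(576J^4g^2L)$. We have $k'\le k\le m$ and $\lambda/k'=gL^2\kappa^2/(2JR\gamma^2)$. So we can choose $R^*\ge1$ of the stated size such that the bound of Lemma 5 is at most $a$ for both $k$ and $k'$.

Let $\pi^*=\pi_{\bar\pi_v}$. Since $\bar\pi_v\in B_1^N$, two applications of Lemma 4 give
$$|v-\bar\pi^*|_\lambda\le\min_{b\in B_1^N}|v-b|_\lambda+2/(9J).\tag{3}$$

Each batch satisfies $\mathbb E|\bar S_b/k-\bar\pi_v|_\lambda\le a$. Lemma 4 then gives $\mathbb E\|\pi^b-\pi^*\|_1\le2\sqrt{La}$. The value $f(u)$ lies between the smallest and the largest of the $\pi^b(u)$, so
$$\mathbb E\|f-\pi^*\|_1\le\sum_b\mathbb E\|\pi^b-\pi^*\|_1\le2g\sqrt{La}.$$

Given $f$, couple $S$ with $S^*\sim\mathrm{Poi}(k'\pi^*)$ so that the expectation of $\|S-S^*\|_1$ is $k'\|f-\pi^*\|_1$. Applying Lemma 5 to $S^*$,
$$\mathbb E|\bar S/k'-\bar\pi^*|_\lambda\le a+2g\sqrt{La}\le3g\sqrt{La}=1/(8J^2).$$
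By Markov's inequality, this distance exceeds $1/(4J)$ with probability at most $1/(2J)$. Combine this with (3) and multiply by $M$. ∎

### 3.3 The Mechanism for an Arbitrary Norm

We cannot compute $R^*$, so we try every scale and select privately.

> **Algorithm 2: Halving Mechanism**
>
> *Public input:* $A$, $n$ and the norm. *Private input:* $x\in\mathbb R^N$.
>
> 1. For each $R\in\{1,2,4,\dots,2^{J-1}\}$, perform $J$ independent runs of the following procedure.
>    - Set $\hat x_0=0$.
>    - For $j=0,\dots,J-1$, let $M_j=2^{-j}n$ and $\lambda_j=M_j/(2JR)$. Run Algorithm 1 with these parameters on $x-\hat x_j$ to get $\hat z$, and set $\hat x_{j+1}=\hat x_j+\hat z$.
>    - Record $\hat x_J$ as a candidate.
> 2. Add the candidate $0$.
> 3. Choose a candidate $\hat x$ with probability proportional to $\exp(-\varepsilon\|x-\hat x\|/4)$, and output $A\hat x$.

**Theorem 5.** *Algorithm 2 is $(\varepsilon,\delta)$-DP. If $\|x\|_1\le n$, its expected error is at most $\mathrm{polylog}(Nn/\delta)\cdot\mathrm{recLB}(A,m)/\varepsilon^2$.*

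*Proof.* By Lemma 6, the $J^3$ calls to Algorithm 1 are together $(\varepsilon/2,\delta)$-DP. Step 3 is the exponential mechanism [MT07] for a score of sensitivity one. It is $(\varepsilon/2,0)$-DP, and its expected error exceeds that of the best candidate by at most $4\ln(J^2+1)/\varepsilon$.

If $R^*>2^{J-1}$, the candidate $0$ has error at most $n\le2R^*$. Otherwise consider a run with $R^*\le R\le2R^*$. With probability at least $1/2$, the conclusion of Lemma 7 holds in all $J$ of its calls. We claim that in this case
$$x-\hat x_j=c_j+b_j\quad\text{with}\quad\|c_j\|\le jR,\quad\|b_j\|_1\le M_j.$$

For $j=0$, take $c_0=0$. If the claim holds for some $j<J$, then
$$|x-\hat x_{j+1}|_{\lambda_j}\le\lambda_j\,jR+\frac{M_j}{2J}=\frac{(j+1)M_j}{2J}.$$
The minimizer in (1) gives a decomposition with $\|c_{j+1}\|\le(j+1)R$ and $\|b_{j+1}\|_1\le M_j/2$. This proves the claim.

Such a run ends with $\|x-\hat x_J\|\le JR+1$. All $J$ runs at this scale fail with probability at most $2^{-J}\le1/n$, and even then the candidate $0$ has error at most $n$. So the best candidate has expected error at most $2JR^*+2$. ∎

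Together with Lemma 3(a), this gives the error bound of Theorem 1.

### 3.4 Computational Complexity

We assume an evaluation oracle for $\|\cdot\|_X$, with inner and outer Euclidean radii of its unit ball included in the input. The only nontrivial step is computing $\theta_v$.

Substitute $\theta=L\lambda A^T\phi$. We must then maximize a concave function of $\phi$ over the dual unit ball, intersected with $\{\phi:\|\lambda A^T\phi\|_\infty\le1\}$. The ellipsoid method solves this problem [GLS88]. On $[-L,L]^N$ we have $\nabla^2\psi\succeq e^{-3L}I$. So a deterministic algorithm finds a point of $[-L,L]^N$ within distance $\zeta$ of $\theta_v$, in time polynomial in the input length, $L$ and $\log(1/\zeta)$.

For this approximate solution, claim 1 of Lemma 4 still holds. Claim 2, and the Hellinger distance in claim 3, change by $O(\zeta)$. Our proofs use claim 3 only with $L$ in place of $L/2$, and only with the distance bounds $1/k$, $1/M$ and $a$. Inequality (3) also has slack, since $2/9<1/4$. An inverse polynomial $\zeta$ therefore suffices. Finite-precision sampling is handled by running the algorithm with $\delta/2$.

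## 4 Results for Pure Privacy

In this section we prove Theorem 2. The notation of Section 3 is no longer in use.

### 4.1 Threshold Tests

The mechanism reads $x$ only through *tests*. A test $(v,b)$ asks whether $\langle v,x\rangle$ exceeds $b$, and returns *hit* or *miss*.

The *load* of type $i$ is the sum of $v_i^2$ over the past tests that hit. Fix a budget $\Gamma$. A test is *admissible* if $\|v\|_\infty\le1/2$ and every load would still be at most $\Gamma$ after a hit.

> **Algorithm 3: Threshold Tests**
>
> *Public input:* $\varepsilon$ and $\Gamma$. *Private input:* $x\in\mathbb R^N$.
>
> - *Setup.* Let $\eta=\varepsilon/(\Gamma+\ln(4N))$. Draw $h\ge0$ with probability $2^{-h-1}$. Draw a hidden list $\Lambda=(u_1,\dots,u_h)$ of independent uniform elements of $U$.
> - *Test $(v,b)$.* Compute $o=e^{\eta(\langle v,x\rangle-b)}\prod_{i\le h}(1+\langle v,u_i\rangle)$. Return hit with probability $o/(1+o)$.

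**Lemma 8.** *For any strategy that adaptively makes at most $T$ admissible tests, Algorithm 3 is $(\varepsilon,0)$-DP. Moreover, let $\alpha=\lceil\eta^{-1}\ln(4T/\beta^2)\rceil$. With probability at least $1-\beta$,*
$$\text{every hit has }\langle v,x\rangle\ge b-\alpha,\quad\text{and every miss has }\langle v,x\rangle\le b+\alpha.\tag{4}$$

*Proof.* We may assume that the strategy is deterministic. Fix a sequence of outcomes, which determines the tests $(v_s,b_s)$. Given the hidden list, this sequence has probability
$$F(x,\Lambda)=\prod_{s\text{ hit}}o_s\Big/\prod_s(1+o_s).$$

Let $u\in U$ and $\tau\in[0,1]$. Put $\theta=\eta\tau\le1$ and $c_s=\langle v_s,u\rangle$. Replacing $x$ by $x+\tau u$ multiplies $o_s$ by $e^{\theta c_s}$. Replacing $\Lambda$ by the extended list $\Lambda u$ multiplies $o_s$ by $1+c_s$.

For $|c|\le1/2$ we have $\ln(1+c)\ge c-c^2$. This and the AM–GM inequality give
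$$e^{\theta c}\le e^{\theta c^2}(1+c)^\theta,\qquad1+oe^{\theta c}\ge1+o(1+\theta c)\ge(1+o)^{1-\theta}\big(1+o(1+c)\big)^\theta.$$
Apply the first bound to the numerator of $F$ and the second to its denominator. Since $\sum_{s\text{ hit}}c_s^2\le\Gamma$,
$$F(x+\tau u,\Lambda)\le e^{\theta\Gamma}F(x,\Lambda)^{1-\theta}F(x,\Lambda u)^\theta.$$

The list $\Lambda u$ is exactly $4N$ times less likely than $\Lambda$, so $\mathbb EF(x,\Lambda u)\le4N\,\mathbb EF(x,\Lambda)$. Hölder's inequality now gives
$$\mathbb EF(x+\tau u,\Lambda)\le e^{\theta(\Gamma+\ln(4N))}\,\mathbb EF(x,\Lambda)=e^{\varepsilon\tau}\,\mathbb EF(x,\Lambda).$$
Changing one coordinate at a time proves privacy.

With probability at least $1-\beta/2$ we have $h\le\log_2(2/\beta)$. Then the product over the list always lies in $[\beta/2,2/\beta]$. Given such a list and the past, a test violates (4) with probability at most $(2/\beta)e^{-\eta\alpha}\le\beta/(2T)$. A union bound completes the proof. ∎

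From now on let
$$D=\lfloor\log_2m\rfloor,\quad P=D+6,\quad\Gamma=\lceil\log_2(3P^2N)\rceil+1,\quad T=\lceil12P^2(d+\varepsilon^2n^2)\rceil.$$
Note that $2^D\le\varepsilon n<2^{D+1}$ and $\alpha\ge(\Gamma+\ln(4N))/\varepsilon$.

### 4.2 The Online Base Decomposition

We maintain the following public state.

- Weights $w\in\mathbb R^N$, initially all $1/N$. They never decrease. **Whenever a test $(v,b)$ hits, each $w_i$ is multiplied by $1+v_i^2$.**
- Subspaces $\{0\}=V_0\subseteq V_1\subseteq\dots\subseteq V_D$, initially trivial.
- For each $j$, an ordered basis $(b_s)$ of $V_j$ and a vector $z_j$ of estimates of the numbers $\langle b_s,x\rangle$.

Define $\|v\|_{(j)}^2=2^j\|v\|_w^2+\|v\|_\infty^2$. Call $v$ *$j$-light* if $\|v\|_\infty\le1/2$ and $\|v\|_w^2\le2^{-j}/4$. A hit on a $j$-light vector increases $\|w\|_1$ by at most $2^{-j}/4$.

Let $\mathrm{res}_j(q)$ be the unique minimizer of $\|\cdot\|_{(j)}$ on $q+V_j$. Suppose $\rho=\mathrm{res}_j(q)\ne0$. By the subgradient optimality condition, there is a probability vector $\mu$, supported on the coordinates where $|\rho_i|=\|\rho\|_\infty$, such that $w'=w+2^{-j}\mu$ satisfies
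$$\rho\perp V_j\text{ in the inner product of }\|\cdot\|_{w'},\qquad\|\rho\|_{w'}^2=2^{-j}\|\rho\|_{(j)}^2.\tag{5}$$
Here $\|\rho\|_{(j)}$ is computed with $w$.

> **Algorithm 4: Insert$(q,j)$, for $q\notin V_j$**
>
> 1. Compute $\rho=\mathrm{res}_j(q)$ and $w'$ as in (5). Scale $\rho$ by a power of two to get $b$ with $1/4<\|b\|_{(j)}\le1/2$.
> 2. Set $w\leftarrow w'$ and append $b$ to the basis of $V_j$.
> 3. Test $(b,\ n-i/\varepsilon)$ for $i=0,1,\dots,\lfloor2\varepsilon n\rfloor$, stopping at the first hit. Append the last threshold tried to $z_j$.

**Lemma 9.** *The vector $b$ is $j$-light when it is tested. If (4) holds and $\|x\|_1\le n$, its estimate is within $2\alpha$ of $\langle b,x\rangle$. At any time, if $p=\sum_sa_sb_s\in V_j$ is $j$-light, then $\|a\|_2\le2$.*

*Proof.* By (5), $2^{-j}/16<\|b\|_{w'}^2\le2^{-j}/4$. This gives the first claim. The second follows from (4), because $|\langle b,x\rangle|\le n$ and the thresholds descend through $[-n,n]$ in steps of $1/\varepsilon\le\alpha$.

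For the third claim, let $w^s$ be the weights right after $b_s$ was appended, and let $p^s=\sum_{i\le s}a_ib_i$. By (5) and the monotonicity of the weights,
$$\|p^s\|_{w^s}^2=\|p^{s-1}\|_{w^s}^2+a_s^2\|b_s\|_{w^s}^2\ge\|p^{s-1}\|_{w^{s-1}}^2+2^{-j}a_s^2/16.$$
Summing over $s$ gives $2^{-j}\|a\|_2^2/16\le\|p\|_w^2\le2^{-j}/4$. ∎

### 4.3 The Interactive Mechanism

The state also includes a scale $r$, initially $1$, counters $c_0,\dots,c_D$, initially $0$, and a vector $y\in\mathbb R^U$, initially all ones.

> **Algorithm 5: Answering a query $q$**
>
> 1. While some $j\in\{0,\dots,D\}$ has $\|\mathrm{res}_j(q)\|_{(j)}>r$, pick such a $j$.
>    - If $c_j<2^j-1$, increment $c_j$. Then for $i=j,\dots,D$ in this order, call Insert$(q,i)$ if $q\notin V_i$.
>    - Otherwise, double $r$ and reset all counters to $0$.
> 2. Let $\rho_j=\mathrm{res}_j(q)$ for $j\le D$, and let $\rho_{D+1}=0$. For $j=1,\dots,D+1$, form the piece $p_j=(\rho_{j-1}-\rho_j)/(5r)$.
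>    - For $j\le D$, let $a_j$ be the coefficient vector of $p_j$ in the basis of $V_j$, and predict $g_j=\langle a_j,z_j\rangle$.
>    - Predict $g_{D+1}=n\langle p_{D+1},\bar y\rangle/\|y\|_1$.
> 3. For each $j$ and each sign $\sigma$, test $(\sigma p_j,\ \sigma g_j+5\alpha)$. At the first hit, make the following *correction* and return to step 1.
>    - If $j\le D$, set $z_j\leftarrow z_j+\sigma\alpha a_j$.
>    - If $j=D+1$, set $y_u\leftarrow y_u(1+\sigma\langle p_j,u\rangle)$ for all $u\in U$.
> 4. If all tests miss, output $5r\sum_jg_j$.

To control bit lengths, after each insertion and each correction we round every $w_i$ up to a multiple of $1/(2NT)$.

The mechanism *aborts*, and answers $0$ from then on, if it is about to make an inadmissible test, to make test number $T+1$, or to double $r$ for the $P$-th time.

**Theorem 6.** *Algorithm 5 is $(\varepsilon,0)$-DP. If $\|x\|_1\le n$ and (4) holds, then for every $t$ the error on $q_t$ is at most $180P^2\alpha\max\{1,\mathrm{detLB}(A_t,m)\}$.*

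We begin with some observations. Step 1 keeps the subspaces nested and never inserts into $V_0$. Hence $\rho_0=q$ and $q=5r\sum_jp_j$, and $p_j\in V_j$ for $j\le D$.

After step 1 we have $\|\rho_j\|_{(j)}\le r$ and $\|\rho_{j-1}\|_{(j)}\le\sqrt2\,r$. Since $(1+\sqrt2)/5<1/2$, the piece $p_j$ is $j$-light for $j\le D$, and $p_{D+1}$ is $D$-light.

Finally, $r$ takes at most $P$ values, so
$$\dim V_j\le P\sum_{i\le j}(2^i-1)\le P\,2^{j+1}.\tag{6}$$

**Lemma 10.** *If step 1 calls for doubling $r$ while processing $q_t$, then $r^2<e(\|w\|_1+1)\,\mathrm{detLB}(A_t,m)^2$.*

*Proof.* Let $j$ be the level picked, and let $k=2^j\le m$. Consider the $k-1$ queries that incremented $c_j$ at the current scale, followed by $q_t$. Let $w^*$ be the vector $w'$ given by (5) for $q_t$. It has $\|w^*\|_1\le\|w\|_1+1$, and it dominates all earlier weights.

By (5), each of these $k$ queries had distance more than $r/\sqrt k$ from the space $V_j$ of its time, in weights dominated by $w^*$. That space contained the preceding queries of the list. So Lemma 1 applies with the weights $w^*$. ∎

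**Lemma 11.** *Suppose $\|x\|_1\le n$ and (4) holds. Then at most $\dim V_j$ corrections are made at each level $j\le D$, and at most $\varepsilon n/4$ at level $D+1$.*

*Proof.* By (4), every correction satisfies $\sigma(\langle p_j,x\rangle-g_j)\ge4\alpha$.

For $j\le D$, let $\xi=(\langle b_s,x\rangle)_s-z_j$ be the vector of estimation errors. Then $\langle p_j,x\rangle-g_j=\langle a_j,\xi\rangle$. By Lemma 9, an insertion increases $\|\xi\|_2^2$ by at most $4\alpha^2$, and a correction changes it by
$$-2\alpha\sigma\langle a_j,\xi\rangle+\alpha^2\|a_j\|_2^2\le-4\alpha^2.$$
So there are no more corrections than insertions.

For level $D+1$, let $v_1,\dots,v_k$ be the signed pieces that hit. Let $\hat x_s$ be the value of $n\bar y/\|y\|_1$ just before the $s$-th of these corrections. That correction multiplies $\|y\|_1$ by $1+\langle v_s,\hat x_s\rangle/n$. Loads never exceed $\Gamma$, so for each $u\in U$,
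$$\sum_s\langle v_s,u\rangle-\Gamma\le\ln y_u\le\ln\|y\|_1\le\ln(2N)+\frac1n\sum_s\langle v_s,\hat x_s\rangle.$$
The vector $x/n$ is a convex combination of elements of $U$. Averaging accordingly,
$$4\alpha k\le\sum_s\langle v_s,x-\hat x_s\rangle\le n(\Gamma+\ln(2N))\le\varepsilon n\alpha.\qquad∎$$

**Lemma 12.** *Suppose $\|x\|_1\le n$ and (4) holds. Then $\|w\|_1\le3P^2-1$ throughout, and the mechanism never aborts.*

*Proof.* Consider the execution up to a possible abort. At a level $1\le j\le D$, an insertion adds at most $\frac54\,2^{-j}$ to $\|w\|_1$, and a correction adds at most $\frac14\,2^{-j}$. By (6) and Lemma 11, the level contributes at most $3P$ in total. Level $D+1$ contributes at most $(\varepsilon n/4)2^{-D}/4\le1/8$. There are at most $T$ roundings, which contribute at most $1/2$. Hence $\|w\|_1\le2+3PD\le3P^2-1$.

We now rule out the three causes of an abort.

*Admissibility.* We have $1+s\ge2^s$ on $[0,1]$. So the load of type $i$ is at most $\log_2(Nw_i)\le\Gamma-1$. Every tested vector is light, and therefore admissible.

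*Number of tests.* By (6) there are at most $4P\varepsilon n$ insertions, each making at most $3\varepsilon n$ tests. By Lemma 11, step 3 is entered at most $d+5P\varepsilon n$ times, each time making at most $2P$ tests. Since $P\ge6$, the total is at most $T$.

*Number of doublings.* Hadamard's inequality gives $\mathrm{detLB}(A_t,m)^2\le m<2^{D+1}$. By Lemma 10, a $P$-th doubling would require $4^{D+5}<3e(D+6)^22^{D+1}$. This is false for every $D\ge0$. ∎

*Proof of Theorem 6.* Algorithm 5 and the analyst together form a strategy that makes at most $T$ admissible tests. The answers are computed from the queries and the test outcomes alone. Privacy therefore follows from Lemma 8.

Assume (4). By Lemma 12 there is no abort. By Lemmas 10 and 12, when $q_t$ is answered,
$$r\le\max\{1,\ 2\sqrt{3e}\,P\,\mathrm{detLB}(A_t,m)\}\le6P\max\{1,\mathrm{detLB}(A_t,m)\}.$$
All tests in the last pass missed, so $|\langle p_j,x\rangle-g_j|\le6\alpha$ for every $j$. The error is thus at most $5r\cdot6\alpha(D+1)\le30Pr\alpha$. ∎

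We have $P=O(\log n)$ and $\alpha=O(\log(Nn)\log(dn/\beta)/\varepsilon)$. So Theorem 6, Lemma 8 and Lemma 3(b) give the error bound of Theorem 2. If $A_t$ has an entry $\pm1$, then $\mathrm{detLB}(A_t,m)\ge1$ and the additive term is unnecessary.

### 4.4 Computational Complexity

There are at most $T$ insertions and corrections. Each $V_j$ is spanned by input queries, and the rounded weights have $O(\log(NT))$ bits. Thus $\mathrm{res}_j(q)$ solves a rational convex quadratic program of polynomial size, and it can be found exactly in polynomial time [KTK79]. The vector $\mu$ in (5) solves a linear program.

The entries of $z_j$ and $y$ are sums or products of at most $T$ rationals of polynomial size. The coins of Algorithm 3 can be sampled exactly in expected polynomial time, by lazily comparing their biases with a uniform random number. This completes the proof of Theorem 2.

## 5 Hardness of Approximating the Optimal Error

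The *density* of a vertex set is the fraction of its pairs that are edges.

**Theorem 7 ([Man17]).** *Assume ETH. There is a constant $c'>0$ such that no polynomial-time algorithm, given an $N$-vertex graph and an integer $k$, can distinguish graphs with a $k$-clique from graphs in which every set of $k$ vertices has density at most $\rho=N^{-1/(\log\log N)^{c'}}$.*

*Proof of Theorem 3.* We may assume that $k\ge2$ and that the graph has an edge. Let $n=8k$, so that $m=k$. Choose $b$ with $k\le2^b<2k$, and take a universal family of polynomially many hash functions $h$ from the vertices to $\mathbb F_2^b$. For each $h$ define
$$A^h_{uv}=\begin{cases}(-1)^{\langle h(u),h(v)\rangle}&\text{if }u=v\text{ or }uv\text{ is an edge},\\0&\text{otherwise.}\end{cases}$$

Apply Theorem 6 with $\beta=1/n$, clipping the answers to $[-n,n]$. Together with Lemma 3(b), this shows that $\mathrm{opt}^\infty_{\varepsilon,\delta}(A^h,n)$ and $\mathrm{detLB}(A^h,k)$ agree up to a factor $O(\log^4N)$.

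Suppose there is a $k$-clique. Some $h$ has fewer than $k/2$ colliding pairs in it, and is therefore injective on $k'\ge k/2$ of its vertices. The corresponding $k'\times k'$ block of $A^h$ is a submatrix of the Hadamard matrix of order $2^b\le4k'$. Its squared singular values sum to $k'^2$, and each is at most $4k'$. So some number $j\ge k'/8$ of them are at least $k'/2$.

By Cauchy–Binet, the squares of the $j\times j$ minors of this block sum to at least $(k'/2)^j$. There are at most $4^{k'}\le2^{16j}$ such minors. Hence $\mathrm{detLB}(A^h,k)\ge2^{-9}\sqrt k$.

Suppose instead that every $k$-set has density at most $\rho$. Then $\rho k^2\ge1$, since there is an edge. By averaging, any set of at most $2k$ vertices spans at most $2\rho k^2$ edges. So for every $h$, a $j\times j$ submatrix $G$ with $j\le k$ has at most $4\rho k^2+j$ nonzero entries. By AM–GM,
$$|\det G|^{2/j}\le\|G\|_F^2/j\le\min\{j,\ 4\rho k^2/j+1\}\le3\sqrt\rho\,k.$$

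The quantity $\max_h\mathrm{opt}^\infty_{\varepsilon,\delta}(A^h,n)$ therefore differs between the two cases by a factor $\Omega(\rho^{-1/4}/\log^4N)$. The theorem follows with $c=c'+1$. ∎

## 6 Conclusions

Linear queries on databases of any size can be answered efficiently with nearly optimal error in any norm, for constant $\varepsilon$. For maximum error this is possible interactively, under pure privacy, and with the optimal dependence on $\varepsilon$.

For general norms, we do not know whether the extra factor $1/\varepsilon$ in Theorem 1 can be removed, or whether the same guarantee can be achieved efficiently under pure privacy. It also remains to determine the best competitive ratio of an interactive mechanism.
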